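\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Wi}{\mathrm W}
\newcommand{\IW}{\mathrm{IW}}
\newcommand{\tp}{^{\mathsf t}}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\tZ}{\widetilde Z}

\begin{document}
\title[The stationary measure of the open matrix KPZ equation]
{The stationary measure of the open matrix KPZ equation in the fan and shock regions}
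\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The matrix stochastic heat equation is a non-commutative version of the
exponentiated Kardar--Parisi--Zhang equation, with values in the $d\times d$
positive definite matrices. We prove that on a bounded interval it has a unique
stationary measure for all real boundary parameters, and we compute this
measure. It is obtained by reweighting two matrix Brownian motions by a zeta
integral of the determinant, continued analytically into the shock region. The
phase diagram has $d$ triple points and $(d+1)(d+2)/2$ phases. The proof goes
through the inverse-Wishart polymer on a strip, for which we also obtain
ergodicity, an exact formula for every Lyapunov exponent, and the limits of
these exponents on wide strips.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The open Kardar--Parisi--Zhang (KPZ) equation is one of very few nonlinear
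stochastic PDEs whose steady state between two unequal reservoirs is known
exactly. This paper solves the same problem for its non-commutative version, a
system of $d(d+1)/2$ coupled equations. Give the real symmetric $d\times d$
matrices the inner product $\tr(AB)$, let $\cP$ be the cone of positive definite
ones, and write $|X|=\det X$. The \emph{open matrix KPZ equation} on $[0,\ell]$ is
\begin{equation}\label{eq:spde}
\begin{gathered}
\partial_tZ=\tfrac12\partial_x^2Z+Z^{1/2}\,\xi\,Z^{1/2},\\
\partial_xZ(t,0)=\big(u-\tfrac{d+1}4\big)Z(t,0),\qquad
\partial_xZ(t,\ell)=-\big(v-\tfrac{d+1}4\big)Z(t,\ell),
\end{gathered}
\end{equation}
where $u,v\in\R$ and $\xi$ is a space-time white noise with values in the
symmetric matrices. Solutions are continuous, $\cP$-valued, and understood in
the mild It\^o sense. They are unique up to a lifetime
(Section~\ref{sec:unique}). For $d=1$, $\log Z$ is the Hopf--Cole solution of
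the open KPZ equation in the convention of \cite{CK}. For $d\ge2$ the equation
is nonlinear in $Z$. As usual, $u+v>0$ is called the fan region and $u+v<0$ the
shock region.

The congruences $Z\mapsto gZg\tp$, $g\in GL_d(\R)$, map solutions to solutions
in law. They play the role of height shifts, and stationarity is defined modulo
them. For a path $f$ in $\cP$ put $\widehat f=f(0)^{-1/2}f\,f(0)^{-1/2}$. A
\emph{stationary measure} is the law of a random continuous path $f$, with
$f(0)=I$ and invariant in law under conjugation by $O(d)$, such that the
solution started from $f$ has infinite lifetime and $\widehat{Z(t,\cdot)}$ has
the law of $f$ for all $t$.

The case $d=1$ has been settled by several methods. Corwin and Knizel \cite{CK}
constructed a stationary measure from the open ASEP. Its description by an
exponential functional of Brownian motion is due to Barraquand and Le Doussal
\cite{BLD}, and was proved in the fan region in \cite{BKWW,BK}. Barraquand,
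Corwin and Yang \cite{BCY} found the analogue for the log-gamma polymer on a
strip. Dunlap, Gu and Rosati \cite{DGR} proved invariance for all $u,v$, and
uniqueness is due to \cite{KM,P2}. Recently Himwich and Wang \cite{HW} continued
the Laplace transform into the shock region, and Schmid and Yang \cite{SY} gave
a short derivation from the open ASEP.

Much less is known for $d\ge2$. Krajenbrink and Le Doussal \cite{KLD}
introduced the equation on the line, and derived by path integrals that Brownian
motion on $\cP$ is invariant. Its lattice version is the inverse-Wishart polymer
of Arista, Bisi and O'Connell \cite{ABO}. Barraquand and Ouyang \cite{BO} placed
this polymer on a strip and found $\sigma$-finite invariant measures in two
regimes, which they call the equilibrium and maximal current regimes. They do
not treat uniqueness, and they leave the law of large numbers as a conjecture.
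We know of no earlier result on \eqref{eq:spde} with boundaries for $d\ge 2$.

\subsection{The stationary measure}
Let $\PP$ be the law on $[0,\ell]$ of Brownian motion on $\cP$,
\begin{equation}\label{eq:bm}
\dd L_x=L_x^{1/2}\,\dd B_x\,L_x^{1/2}+\tfrac{d+1}4L_x\,\dd x,\qquad L_0=I,
\end{equation}
where $B$ is a standard Brownian motion in the symmetric matrices. For a
positive definite quadratic form $Q$ on $\R^{d\times d}$ and
$\operatorname{Re}s>\frac{d-1}2$, set
\begin{equation}\label{eq:zeta}
\zeta_s(Q):=\frac{\int_{\R^{d\times d}}|\det g|^{2s-d}e^{-Q(g)}\,\dd g}
{\int_{\R^{d\times d}}|\det g|^{2s-d}e^{-\tr(gg\tp)}\,\dd g}.
\end{equation}
This function extends to an entire function of $s$ (Lemma~\ref{lem:zeta}). For
two paths $L,R$ put
\[
Q_{L,R}(g):=\int_0^\ell\tr\big(gR_xg\tp L_x^{-1}\big)\,\dd x .
\]
Finally, let $Y$ be the process \eqref{eq:bm} run at twice the speed, and set
\begin{equation}\label{eq:Kcont}
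\mathfrak K_\ell(u,v):=\E\bigg[|Y_\ell|^{v}\,\Big|\int_0^\ell Y_x\,\dd x\Big|^{-(u+v)}\bigg].
\end{equation}
Let $Y^*$ have the law of $Y$ reweighted by the integrand in \eqref{eq:Kcont}.

\begin{theorem}\label{thm:main}
For all $d\ge1$, $\ell>0$ and $u,v\in\R$, the equation \eqref{eq:spde} has
exactly one stationary measure $\mathsf P_{u,v}$. It is given by
\begin{equation}\label{eq:main}
\frac{\dd\mathsf P_{u,v}}{\dd\PP}(L)=\frac1{\mathfrak K_\ell(u,v)}
\int\Big(\frac{|R_\ell|}{|L_\ell|}\Big)^{v}\,\zeta_{u+v}(Q_{L,R})\,\PP(\dd R).
\end{equation}
Moreover, under $\mathsf P_{u,v}$,
\begin{equation}\label{eq:logdet}
\big(\log|L_x|\big)_{x\in[0,\ell]}\overset{\rm law}=
\Big(\sqrt{d/2}\;\mathbb B_x-\tfrac12\log|Y^*_x|\Big)_{x\in[0,\ell]},
\end{equation}
where $\mathbb B$ is a standard real Brownian motion independent of $Y^*$.
\end{theorem}

For $d=1$ we have $\zeta_s(Q_{L,R})=(\int_0^\ell R_x/L_x\,\dd x)^{-s}$, and
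\eqref{eq:logdet} is the formula of \cite{BLD}. For $d\ge2$ the form $Q_{L,R}$
is not a tensor product, and this simplification is lost.

\begin{remark}
The integral \eqref{eq:zeta} diverges in the shock region. There one can use the
classical functional equation \cite{St,GJ}, which in our normalization reads
\[
\zeta_s(Q)=(\det Q)^{-1/2}\,\zeta_{d/2-s}(Q^{-1}),
\]
with $Q$ viewed as an operator on $\R^{d\times d}$. The right-hand side is a
convergent positive integral whenever $s<1/2$. For $d\ge3$ there remains a
window $\frac12<u+v<\frac{d-1}2$ where neither formula is visibly positive. That
\eqref{eq:main} is nonnegative there is part of the theorem. The proofs do not
use the functional equation.
\end{remark}

\subsection{The phase diagram}
For $j=1,\dots,d$ set
\begin{equation}\label{eq:w}
\rho_j:=\frac{d+1-2j}4,\qquad w_j:=\min\{0,\;u-\rho_j,\;v+\rho_j\}.
\end{equation}
Let $\mathfrak m(u,v)$ be the macroscopic slope of the scalar stationary
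profile. It equals $u$ if $u<\min\{0,v\}$, it equals $-v$ if $v<\min\{0,u\}$,
and it vanishes if $u,v\ge0$.

\begin{theorem}\label{thm:phase}
For all $u,v\in\R$,
\[
\lim_{\ell\to\infty}\frac1\ell\log\mathfrak K_\ell(u,v)=\sum_{j=1}^d(w_j^2-\rho_j^2).
\]
If $(u,v)$ is on none of the half-lines $\{u-\rho_j=v+\rho_j<0\}$, then under
$\mathsf P_{u,v}$, as $\ell\to\infty$,
\[
\frac1\ell\log|L_\ell|\longrightarrow\sum_{j=1}^d\mathfrak m(u-\rho_j,\,v+\rho_j)
\quad\text{in probability.}
\]
\end{theorem}

Thus the phase diagram is a superposition of $d$ translates of the scalar one,
with triple points $(\rho_j,-\rho_j)$ on the line $u+v=0$. The phases are
indexed by pairs $(l,r)$ with $l+r\le d$: the first $l$ summands are governed by
the left boundary, the last $r$ by the right boundary, and the others vanish.
The slope jumps across each of the $d$ parallel coexistence lines in the shock
region. For the scalar diagram, with sharper asymptotics, see \cite{HY,BW,Ou}.

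\subsection{The polymer on a strip}
We first solve the lattice model (Theorems~\ref{thm:polymer} and
\ref{thm:lyap}). In particular we prove the law of large numbers on the strip
for each eigenvalue separately, both in the fan and in the shock region.

Our starting point is the two-layer weight of \cite{BCY,BO}. Integrating out a
zero mode and then continuing in $u+v$ is the strategy of \cite{BLD,BCY}, and
obtaining the growth rate from the normalizing constant follows \cite{Ba}. Three
further points make the matrix case work. First, although ratios of neighboring
matrices do not form a Markov chain \cite{BO}, the configuration modulo
congruence does, and this chain satisfies Doeblin's condition. Second, the zero
mode ranges over $GL_d(\R)$ and produces \eqref{eq:zeta}. Third, the normalizing
constant has a positive representation for all $u,v$ in terms of a single matrix
walk. The last point rests on an observation about spectra of ratios of walks
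that appears in \cite[Lemma~8]{OC} and \cite[Remark~3.18]{ABO}.

\begin{remark}
For $d=1$, Section~\ref{sec:conv} proves the convergence of the log-gamma
polymer on a strip to the open KPZ equation, assumed in \cite{BCY}, in the case
of stationary initial data. For $d\ge2$ we prove global existence for
\eqref{eq:spde} only from stationary data, and we compute Lyapunov exponents
only on the lattice. We do not obtain a matrix version of the continuous dual
Hahn formula of \cite{CK,HW}.
\end{remark}

\subsection*{Outline of the paper}
Section~\ref{sec:polymer} states the results for the polymer and introduces the
auxiliary objects. The finite-width statements are proved in
Section~\ref{sec:proofs}. Section~\ref{sec:conv} passes to the continuum and
proves Theorem~\ref{thm:main}. Section~\ref{sec:asym} proves the phase diagrams.

\section{The inverse-Wishart polymer on a strip}\label{sec:polymer}
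The measure $\mu(\dd X)=|X|^{-(d+1)/2}\dd X$ on $\cP$ is invariant under
congruences and under inversion. For $\alpha>\frac{d-1}2$ and $S\in\cP$,
\begin{equation}\label{eq:gamma}
\int|X|^\alpha e^{-\tr(SX)}\mu(\dd X)=\Gamma_d(\alpha)|S|^{-\alpha},\qquad
\Gamma_d(\alpha)=\pi^{d(d-1)/4}\prod_{j=1}^d\Gamma\big(\alpha-\tfrac{j-1}2\big).
\end{equation}
The Wishart law $\Wi(\alpha)$ has $\mu$-density
$|X|^\alpha e^{-\tr X}/\Gamma_d(\alpha)$, and $\IW(\alpha)$ is its image under
inversion. See \cite[Chapter~3]{GN} for their standard properties.

Let $V_1,V_2,\dots$ be independent random elements of $\cP$, each invariant in
law under conjugation by $O(d)$. The \emph{walk} with these steps is
\[
X_0=I,\qquad X_m=X_{m-1}^{1/2}V_mX_{m-1}^{1/2}.
\]
Its law does not change if we instead set $X_m=GV_mG\tp$ for any $G$ that
depends on the past and satisfies $GG\tp=X_{m-1}$. In particular $gXg\tp$ is
the walk started from $gg\tp$.

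Fix $N\ge2$ and parameters with
\begin{equation}\label{eq:adm}
\theta_0:=\theta-\tfrac{d-1}2>0,\qquad u,v>-\theta_0 .
\end{equation}
Throughout, $s:=u+v$ and $a:=\theta-\rho_1$. The polymer is the following chain
$Z_n=(Z_n(0),\dots,Z_n(N))\in\cP^{N+1}$. From time $n$ to time $n+1$, each site
$i\equiv n+1\pmod2$ receives the value
\[
Z_{n+1}(i)=S^{1/2}WS^{1/2},\qquad S=\sum_{0\le j\le N,\ |j-i|=1}Z_n(j),
\]
and the other sites keep their values. The matrices $W$ are independent, with
law $\IW(\theta+u)$ at $i=0$, $\IW(\theta+v)$ at $i=N$, and $\IW(2\theta)$
otherwise. This is the model of \cite{BO} read along a zigzag path. The
transition kernel commutes with congruences, so the class $[Z_n]$ in
$\mathbb X:=\cP^{N+1}/GL_d(\R)$ is a Markov chain. We identify laws on
$\mathbb X$ with $O(d)$-invariant laws of configurations $L$ with $L_0=I$.

Given a parity $\sigma\in\{0,1\}$, call a site $i$ \emph{late} if
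$i\equiv\sigma$ and \emph{early} otherwise. Each edge $e=\{i-1,i\}$ has a late
endpoint $e^+$ and an early endpoint $e^-$. Let $\PP_\sigma$ be the law of the
$N$-step walk whose $i$-th step is $\IW(\theta)$ for late $i$ and $\Wi(\theta)$
for early $i$. Put
\[
Q^\sigma_{L,R}(g):=\sum_e\tr\big(gR_{e^+}g\tp L_{e^-}^{-1}\big).
\]
Let $Y_0,\dots,Y_{2N}$ be the walk whose steps $V_m$ are $\IW(\theta)$ for odd
$m$ and $\Wi(\theta)$ for even $m$. Set
\begin{equation}\label{eq:KN}
\Sigma_N:=\sum_{i=1}^NY_{2i-1},\qquad K_N:=\E\big[|Y_{2N}|^v|\Sigma_N|^{-s}\big],
\end{equation}
and let $\PP^*$ be the law reweighted by this integrand.

\begin{theorem}\label{thm:polymer}
Assume \eqref{eq:adm}. Then $K_N<\infty$, and the following hold.
\begin{enumerate}[(i)]
\item The formula
\begin{equation}\label{eq:pi}
\frac{\dd\pi_\sigma}{\dd\PP_\sigma}(L)=\frac1{K_N}\int
\Big(\frac{|R_N|}{|L_N|}\Big)^v\zeta_s(Q^\sigma_{L,R})\,\PP_\sigma(\dd R)
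\end{equation}
defines probability measures $\pi_0,\pi_1$ on $\mathbb X$, and the chain maps
each to the other. From any initial state, the total variation distance between
the law of $[Z_n]$ and $\pi_{n\bmod2}$ decays exponentially.
\item Under $\pi_\sigma$, the vector $(|L_i|/|L_{i-1}|)_{i=1}^N$ has the
$\PP^*$-law of the vector whose $i$-th entry is $|V_{2i}|^{-1}$ for late $i$ and
$|V_{2i-1}|^{-1}$ for early $i$.
\end{enumerate}
\end{theorem}

Define
\[
\gamma^{(d)}_N(\theta,u,v):=-\frac1N\,\partial_\theta\log\big(\Gamma_d(\theta)^{2N}K_N\big).
\]
For $1\le k\le d$ let $\gamma_{k,N}$ be $\gamma_N^{(k)}$ evaluated at
$(\theta-\frac{d-k}4,\,u-\frac{d-k}4,\,v-\frac{d-k}4)$, and put
$\gamma_{0,N}=0$. Let $\psi=\Gamma'/\Gamma$.

\begin{theorem}\label{thm:lyap}
Assume \eqref{eq:adm}.
\begin{enumerate}[(i)]
\item For any initial state and any site $i$, the $k$-th largest eigenvalue of
$Z_n(i)$ satisfies, almost surely,
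\[
\lim_{n\to\infty}\frac2n\log\lambda_k(Z_n(i))=\gamma_{k,N}-\gamma_{k-1,N}.
\]
\item Let $b_1\le\dots\le b_d$ be the $d$ smallest, with multiplicity, of the
numbers $\min\{0,u-\rho_1+\frac m2\}$ and $\min\{0,v-\rho_1+\frac m2\}$,
$m=0,1,2,\dots$. Then
\[
\lim_{N\to\infty}(\gamma_{k,N}-\gamma_{k-1,N})=-\psi(a+b_k)-\psi(a-b_k).
\]
\end{enumerate}
\end{theorem}

For example, when $u+v=0$ we get
$\gamma_N^{(d)}=-\partial_\theta\log(\Gamma_d(\theta+u)\Gamma_d(\theta-u))$ for
every $N$.

\subsection{The zeta integral}
\begin{lemma}\label{lem:zeta}
The function $\zeta_s(Q)$ extends to a jointly continuous function of $(s,Q)$
that is entire in $s$. For $s$ in a compact set,
$|\zeta_s(Q)|\le C(\|Q\|+\|Q^{-1}\|)^C$. For $h\in GL_d(\R)$, the form
$Q_h(g)=Q(gh)$ satisfies $\zeta_s(Q_h)=|\det h|^{-2s}\zeta_s(Q)$.
\end{lemma}
\begin{proof}
Write $g=kt$ with $k\in O(d)$ and $t$ upper triangular. Then $\dd g$ is a
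multiple of $\prod_j|t_{jj}|^{d-j}\,\dd t\,\dd k$. Since $O(d)$ contains the
diagonal sign matrices, each $t_{jj}$ may range over $\R$. Hence
\[
\zeta_s(Q)=c_d\int_{\R^d}\phi_Q(t_{11},\dots,t_{dd})
\prod_{j=1}^d\frac{|t_{jj}|^{2s-j}}{\Gamma(s-\frac{j-1}2)}\,\dd t_{jj},
\]
where $\phi_Q$ is the integral of $e^{-Q(kt)}$ over $k$ and the off-diagonal
entries of $t$. It is classical that $|t|^{2z-1}/\Gamma(z)$ is an entire family
of tempered distributions on $\R$. The Schwartz function $\phi_Q$ depends
continuously on $Q$, and its seminorms grow at most polynomially in
$\|Q\|+\|Q^{-1}\|$. This gives the first two claims. The third is a change of
variables in \eqref{eq:zeta}, continued in $s$.
\end{proof}

\subsection{Triangular representation of walks}
As in \cite[Appendix~C]{ABO2}, we use Cholesky factors. Write
$V_m=g_mg_m\tp$ with $g_m$ lower triangular with positive diagonal, and put
\[
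G_{m,m'}:=g_{m+1}\cdots g_{m'},\qquad D_{m,m'}(j):=(G_{m,m'})_{jj}^2=\prod_{m<r\le m'}(g_r)_{jj}^2 .
\]
The walk can be realized as $X_m=G_{0,m}G_{0,m}\tp$. By Bartlett's
decomposition, the diagonal entries of $g_m$ are independent for both Wishart
and inverse-Wishart steps, and
\begin{equation}\label{eq:bartlett}
\E(g_m)_{jj}^{2c}=\frac{\Gamma(a+\rho_j+c)}{\Gamma(a+\rho_j)}\ \text{ for }\Wi(\theta),\qquad
\E(g_m)_{jj}^{2c}=\frac{\Gamma(a-\rho_j-c)}{\Gamma(a-\rho_j)}\ \text{ for }\IW(\theta).
\end{equation}
These are finite for $c>-\theta_0$ and for $c<\theta_0$, respectively. Below,
$\wedge^k$ is the $k$-th exterior power, with $\|\wedge^0G\|=1$.

\begin{lemma}\label{lem:tri}
For any walk and any finite nonempty set of times $J$,
\begin{equation}\label{eq:sandwich}
\prod_{j=1}^d\max_{m\in J}D_{0,m}(j)\ \le\ \Big|\sum_{m\in J}X_m\Big|\ \le\
(d\,\#J)^d\max\prod_{k=0}^{d-1}\big\|\wedge^{d-k}G_{m_k,m_{k+1}}\big\|^2,
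\end{equation}
where $m_0=0$ and the last maximum is over $m_1\le\dots\le m_d$ in $J$.
Moreover, for $p\ge0$ and $G=G_{m,m'}$,
\begin{equation}\label{eq:wedge}
\E\big[\|\wedge^kG\|^{2p}|GG\tp|^v\big]\le C_{d,p}\,
\E\Big[\prod_{j\le k}D_{m,m'}(j)^{p+v}\prod_{j>k}D_{m,m'}(j)^v\Big].
\end{equation}
\end{lemma}
\begin{proof}
The determinant of $X\in\cP$ is the product of its Cholesky pivots. The $j$-th
pivot is $\min\{x\tp Xx:x_j=1,\ x_i=0\text{ for }i>j\}$, which is monotone in
$X$. The $j$-th pivot of $X_m$ is $D_{0,m}(j)$. This gives the lower bound.

By the Cauchy--Binet formula, $|\sum_JX_m|$ is a sum of at most $(d\,\#J)^d$
terms $\|G_{0,m_1}x_1\wedge\dots\wedge G_{0,m_d}x_d\|^2$ with $x_i$ coordinate
vectors. Factor out $G_{0,m_1}$, discard the unit vector $x_1$, factor out
$G_{m_1,m_2}$, and so on. This gives the upper bound.

Finally, $\|\wedge^kG\|^2$ is at most the sum of the $k\times k$ principal
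minors of $GG\tp$. The law of $GG\tp$ is invariant under permutations of the
coordinates, and its leading minor is $\prod_{j\le k}D_{m,m'}(j)$. This gives
\eqref{eq:wedge}.
\end{proof}

\section{Proofs for the polymer}\label{sec:proofs}
We prove Theorem~\ref{thm:polymer} first for $s>\frac{d-1}2$, and then continue
it analytically. We assume \eqref{eq:adm} throughout.

\subsection{Two technical lemmas}
\begin{lemma}\label{lem:finite}
Let $X_0,\dots,X_n$ be a walk each of whose steps is $\Wi(\theta)$ or
$\IW(\theta)$. Let $J\subset\{0,\dots,n\}$ have smallest element $m_-$ and
largest element $m_+$. Suppose that the steps up to time $m_-$ are
$\IW(\theta)$ and the steps after time $m_+$ are $\Wi(\theta)$. Then
$\omega:=|X_n|^v|\sum_{m\in J}X_m|^{-s}$ is integrable.
\end{lemma}
\begin{proof}
Let $s\ge0$ and $c_j\in[-u,v]$. The exponents $c_j+u$ and $v-c_j$ are
nonnegative and sum to $s$, so the lower bound in \eqref{eq:sandwich} gives
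\begin{equation}\label{eq:fanub}
\omega\le\prod_{j=1}^dD_{0,m_-}(j)^{-u}\,D_{m_-,m_+}(j)^{c_j}\,D_{m_+,n}(j)^v .
\end{equation}
By \eqref{eq:adm} we can choose $|c_j|<\theta_0$, and \eqref{eq:bartlett}
applies.

Let $s<0$. Use the upper bound in \eqref{eq:sandwich}, replace the maximum by a
sum, and apply \eqref{eq:wedge} with $p=-s$ on each time interval. With
$m_{d+1}=n$, independence gives
\begin{equation}\label{eq:shockub}
\E\omega\le C(\#J)^C\max\prod_{k=0}^d
\E\Big[\prod_{j\le d-k}D_{m_k,m_{k+1}}(j)^{-u}\prod_{j>d-k}D_{m_k,m_{k+1}}(j)^v\Big].
\end{equation}
Here $|u|,|v|<\theta_0$, by \eqref{eq:adm} and $s<0$, so this is finite.
\end{proof}

The lemma applies to $Y$ with $J$ the odd times, so $K_N<\infty$. It also
applies to $R\sim\PP_\sigma$ with $J$ the late sites. Since $\log\omega$ is
linear in $(u,v)$, the variable $\omega$ is locally dominated, uniformly in
$(u,v)$, by an integrable one. In particular $K_N$ is real analytic in $(u,v)$.

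\begin{lemma}\label{lem:doeblin}
The chain $([Z_{2n+\sigma}])_{n\ge0}$ satisfies Doeblin's condition. Its unique
invariant law $\bar\pi_\sigma$ is such that $\bar\pi_\sigma(f)$ is real analytic
in $(u,v)\in(-\theta_0,\infty)^2$ for every bounded measurable $f$.
\end{lemma}
\begin{proof}
We have $\lambda_{\min}(W)S\le S^{1/2}WS^{1/2}\le\lambda_{\max}(W)S$. Let $S_0$
be the sum of the initial values at the late sites. By induction, after any
fixed number $n>N$ of steps every site has a value between $\kappa_-S_0$ and
$\kappa_+S_0$, where $0<\kappa_-\le \kappa_+<\infty$ depend only on the matrices
$W$. So with probability at least $1/2$ the chain lies in a compact subset of
$\mathbb X$ that does not depend on the initial state. Two further steps renew
every site, and their transition density on $\cP^{N+1}$ is positive and jointly
continuous. This gives a uniform minorization.

Hence $1$ is a simple isolated eigenvalue of the two-step transition operator on
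bounded functions. This operator is holomorphic in $(u,v)$ in operator norm,
because the densities of $\IW(\theta+u)$ and $\IW(\theta+v)$ are holomorphic in
$L^1(\mu)$. The associated Riesz projection is therefore holomorphic near each
real point, and at real points it is $f\mapsto\bar\pi_\sigma(f)$.
\end{proof}

\subsection{The beginning regime}
Let $k(X,X')=|XX'^{-1}|^\theta e^{-\tr(XX'^{-1})}$. Up to the factor
$\Gamma_d(\theta)$, this is the $\mu$-density of an $\IW(\theta)$ step from $X$
to $X'$, and also of a $\Wi(\theta)$ step from $X'$ to $X$. Following
\cite{BCY,BO}, define on pairs of configurations
\begin{equation}\label{eq:wt}
\wt_\sigma(L,M):=\Big(\frac{|M_0|}{|L_0|}\Big)^u\Big(\frac{|M_N|}{|L_N|}\Big)^v
\prod_ek(L_{e^-},L_{e^+})\,k(M_{e^-},M_{e^+})\,e^{-\tr(M_{e^+}L_{e^-}^{-1})},
\end{equation}
and put $\wt_\sigma(L):=\int\wt_\sigma(L,M)\prod_i\mu(\dd M_i)$.

\begin{proposition}\label{prop:begin}
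If $s>\frac{d-1}2$, then $\bar\pi_\sigma$ has the density \eqref{eq:pi} and
satisfies Theorem~\ref{thm:polymer}(ii).
\end{proposition}
\begin{proof}
For a congruence-invariant function $f\ge0$ and a site $y$, set
\[
\nu_\sigma(f):=\int f(L)\wt_\sigma(L)\Big|_{L_y=I}\ \prod_{i\ne y}\mu(\dd L_i).
\]
This does not depend on $y$. Indeed, integrating out all coordinates other than
$y$ and $y'$ leaves an invariant function $H$ of two matrices. It satisfies
$H(I,X)=H(X^{-1},I)$, and $\mu$ is invariant under inversion.

\smallskip\noindent(i) \emph{Invariance.} Take $y$ late for $\sigma$, so that it
is not updated at the next step. Every edge has exactly one updated endpoint.
Applying Lemma~\ref{lem:local} at each updated site shows that one step of the
chain maps $\nu_\sigma$ to $\nu_{1-\sigma}$.

\smallskip\noindent(ii) \emph{The density.} Take $y=0$. Given $M_0=gg\tp$, the
factors $k$ make $L$ and $R:=g^{-1}M(g^{-1})\tp$ independent with law
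$\PP_\sigma$. The image of $|\det g|^{-d}\dd g$ under $g\mapsto gg\tp$ is a
multiple of $\mu$. Hence \eqref{eq:zeta} and \eqref{eq:gamma} give
\begin{equation}\label{eq:first}
\nu_\sigma(f)=\Gamma_d(\theta)^{2N}\Gamma_d(s)\,
\E\big[f(L)\,|L_N|^{-v}|R_N|^v\,\zeta_s(Q^\sigma_{L,R})\big].
\end{equation}

\smallskip\noindent(iii) \emph{Determinants.} Fix $M_0$, and run the independent
walks $L$ and $M$ one move at a time. To go from site $i-1$ to site $i$, move
$M$ first if $i$ is late, and move $L$ first if $i$ is early. In both cases the
intermediate pair is $(L_{e^-},M_{e^+})$.

Let $(A,B)$ be the current positions of the two walks. If $B$ moves with step
$V$, the spectrum of $BA^{-1}$ becomes that of $V\,B^{1/2}A^{-1}B^{1/2}$. If $A$
moves with step $V$, it becomes that of $V^{-1}A^{-1/2}BA^{-1/2}$. Since $V$ is
invariant under conjugation, the spectrum of $BA^{-1}$ evolves like the spectrum
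of a single walk started from $M_0$. This walk uses the steps of $M$ and the
inverses of the steps of $L$, and the identity in law holds jointly with the
determinants of the steps. With our order of moves its steps alternate between
$\IW(\theta)$ and $\Wi(\theta)$, so it is $M_0^{1/2}Y_mM_0^{1/2}$. The step of
$L$ into site $i$ has determinant $|V_{2i}|^{-1}$ for late $i$ and
$|V_{2i-1}|^{-1}$ for early $i$.

The remaining factors of \eqref{eq:wt} depend only on these spectra. Their
product is $|M_0|^s|Y_{2N}|^ve^{-\tr(M_0\Sigma_N)}$. We integrate over $M_0$
using \eqref{eq:gamma}. For $f$ a function $\varphi$ of the determinant ratios,
this gives
\begin{equation}\label{eq:second}
\nu_\sigma(f)=\Gamma_d(\theta)^{2N}\Gamma_d(s)\,\E\big[\varphi\,|Y_{2N}|^v|\Sigma_N|^{-s}\big],
\end{equation}
where $\varphi$ is evaluated at the vector in Theorem~\ref{thm:polymer}(ii).
Taking $\varphi=1$ shows that $\nu_\sigma$ is finite. By (i), its normalization
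is $\bar\pi_\sigma$, and the claims follow from \eqref{eq:first} and
\eqref{eq:second}.
\end{proof}

\subsection{Analytic continuation}
\begin{proof}[Proof of Theorem~\ref{thm:polymer}]
Let $f$ be bounded and measurable with compact support in $\mathbb X$. For
$s>\frac{d-1}2$ we know that
\begin{equation}\label{eq:cont}
K_N\,\bar\pi_\sigma(f)=\E\big[f(L)\,|L_N|^{-v}|R_N|^v\,\zeta_s(Q^\sigma_{L,R})\big].
\end{equation}
The left-hand side is real analytic on $(-\theta_0,\infty)^2$.

For the right-hand side, let $T$ be the sum of the $R_i$ over the late sites.
When $L$ is in the support of $f$, the form $Q^\sigma_{L,R}(g)$ is comparable to
$\tr(gTg\tp)$, uniformly in $R$. By Lemma~\ref{lem:zeta},
\[
\zeta_s(Q^\sigma_{L,R})=|T|^{-s}\zeta_s(Q'),\qquad Q'(g):=Q^\sigma_{L,R}(gT^{-1/2}),
\]
and $Q'$ stays in a compact set of positive definite forms. By
Lemma~\ref{lem:finite}, the integrand is dominated locally uniformly for complex
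$u,v$ with real parts above $-\theta_0$. So the right-hand side is analytic too.

Thus \eqref{eq:cont} holds for all $u,v>-\theta_0$. Since $f$ is arbitrary,
\eqref{eq:pi} is the density of $\bar\pi_\sigma$. In particular it is
nonnegative and has integral one. The rest of (i) follows from
Lemma~\ref{lem:doeblin}. Part (ii) is obtained by continuing
\eqref{eq:second}, divided by the total mass, in the same way.
\end{proof}

\subsection{Lyapunov exponents}
\begin{proof}[Proof of Theorem~\ref{thm:lyap}(i)]
Fix the edge $e=\{i-1,i\}$. Let $\delta_n$ be $\log|Z_n(e^+)|-\log|Z_n(e^-)|$,
computed with the parity of $n$. This is a function of $[Z_n]$. The two
endpoints exchange roles at each step, so $\delta_1+\dots+\delta_n$ telescopes
to the change in log-determinant of the late endpoint.

By Theorem~\ref{thm:polymer}(ii), the stationary law of $\delta_n$ is the
$\PP^*$-law of $-\log|V_{2i}|$ for one parity, and of $\log|V_{2i-1}|$ for the
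other. These are integrable by H\"older's inequality, because the weight in
\eqref{eq:KN} has a moment of order greater than one by
Lemma~\ref{lem:finite}. The ergodic theorem for Doeblin chains
\cite[Chapter~17]{MT} gives, at every site,
\[
\lim_{n\to\infty}\frac2n\log|Z_n(\cdot)|=\E^*\big[\log|V_{2i-1}|-\log|V_{2i}|\big].
\]
The limit is the same for all $i$, since adjacent edges share a site. Now
$\Gamma_d(\theta)^{2N}K_N$ is the integral of
\begin{equation}\label{eq:convex}
\prod_{i=1}^N\big(|V_{2i}|/|V_{2i-1}|\big)^\theta
\end{equation}
against a positive measure that does not depend on $\theta$. Averaging over $i$
identifies the limit as $\gamma_N^{(d)}$.

Next let $\mathcal I$ be a set of $k$ indices, and write $X_{\mathcal I}$ for
the principal submatrix. If $W\sim\IW(\alpha)$, then
$(S^{1/2}WS^{1/2})_{\mathcal I}$ has the law of
$S_{\mathcal I}^{1/2}W'S_{\mathcal I}^{1/2}$, where $W'$ is a $k\times k$ matrix
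with law $\IW(\alpha-\frac{d-k}2)$ \cite[Section~3.4]{GN}. So
$(Z_n)_{\mathcal I}$ is the polymer in dimension $k$, with $\theta,u,v$ each
lowered by $\frac{d-k}4$. These parameters satisfy \eqref{eq:adm} in dimension
$k$. Hence every $k\times k$ principal minor grows at rate $\gamma_{k,N}$. The
product $\lambda_1\cdots\lambda_k$ lies between the largest of these minors and
their sum, so it grows at the same rate.
\end{proof}

\section{Convergence to the open matrix KPZ equation}\label{sec:conv}
This section proves Theorem~\ref{thm:main}. We fix $\ell>0$ and $u,v\in\R$.

\subsection{Local solutions and uniqueness}\label{sec:unique}
The Robin heat kernel of \eqref{eq:spde} obeys the usual Gaussian and H\"older
bounds on bounded time intervals \cite{CS,P1}. The coefficient
$\Lambda(X):H\mapsto X^{1/2}HX^{1/2}$ is Lipschitz and invertible on compact
subsets of $\cP$. If it is extended from such a set to a bounded Lipschitz
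function, the equation has a pathwise unique global solution \cite{Wa}. These
solutions are consistent up to exit times, so \eqref{eq:spde} has a unique
maximal solution.

For $g\in GL_d(\R)$, the process $gZg\tp$ solves the equation with noise
$O\xi O\tp$, where $O=(gZg\tp)^{-1/2}gZ^{1/2}$ is orthogonal. This noise is
again white. So the solution modulo congruence is a Markov process, killed at
its lifetime. Let $P_t$ be its kernel. The next proof uses a coupling with
singular drift, as in \cite{Wang}.

\begin{lemma}\label{lem:unique}
There is at most one stationary measure.
\end{lemma}
\begin{proof}
Suppose there are two. The positive and negative parts of their difference are
also invariant, so there are two mutually singular ones. Hence there are a
congruence-invariant Borel set $\mathcal A$ and paths $f,f'$ with
$P_T(f,\mathcal A)=1$ and $P_T(f',\mathcal A)=0$ for all $T\in\{1/n:n\ge1\}$.

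Let $\mathcal C\subset\cP$ be a compact neighborhood of the convex hull of the
ranges of $f$ and $f'$, and extend $\Lambda$ from $\mathcal C$ as above. Let $Z$
solve the resulting equation from $f$. On $[0,T]$, with the same boundary
conditions, let $\Delta$ solve
\[
\partial_t\Delta=\tfrac12\partial_x^2\Delta+\frac T{T-t}
\Big(\Lambda(Z)-\Lambda\big(Z-\tfrac{T-t}T\Delta\big)\Big)\xi,\qquad\Delta(0)=f-f'.
\]
Its coefficient vanishes at $\Delta=0$ and is Lipschitz in $\Delta$, uniformly
in $T$. Then $Z':=Z-\frac{T-t}T\Delta$ starts at $f'$, satisfies $Z'(T)=Z(T)$,
and solves
\[
\partial_tZ'=\tfrac12\partial_x^2Z'+T^{-1}\Delta+\Lambda(Z')\xi .
\]
As $T\to0$, both $Z-f$ and $\Delta-(f-f')$ tend to zero in probability,
uniformly on $[0,T]\times[0,\ell]$. So $Z'$ is close to
$\frac tTf+(1-\frac tT)f'$. Fix $T$ so small that, on an event $\mathcal E$ of
positive probability, $Z$ and $Z'$ stay in the interior of $\mathcal C$ and
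$\|\Delta\|<\|f-f'\|+1$ up to time $T$.

Stop the drift $T^{-1}\Lambda(Z')^{-1}\Delta$ when one of these conditions
fails. It is then bounded. By Girsanov's theorem, under an equivalent measure
$Z'$ solves \eqref{eq:spde} from $f'$ up to that time. On $\mathcal E$ we have
$Z'(T)=Z(T)\in\mathcal A$ almost surely. So $P_T(f',\mathcal A)>0$, a
contradiction.
\end{proof}

\subsection{Convergence of the stationary measures}
From now on
\[
\eps:=\ell/N,\qquad\theta:=1/\eps,\qquad\kappa:=\theta-\tfrac{d+1}4,
\]
and site $i$ is placed at $x=\eps i$. Bounds on the $L^p$ norm $\|\cdot\|_p$
hold for every $p<\infty$, uniformly in $N\ge N_0(p)$. We use the Thompson
metric
\[
\dist(X,X'):=\inf\{r\ge0:e^{-r}X\le X'\le e^rX\}.
\]
It is invariant under congruences, and its closed balls are compact and convex.

Rescale the walks $L,R,Y$ by multiplying each $\IW(\theta)$ step by $\kappa$ and
dividing each $\Wi(\theta)$ step by $\kappa$. We mark rescaled walks with a
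tilde. The law $\IW(\alpha)$ has mean $(\alpha-\frac{d+1}2)^{-1}I$. Every
rescaled step $U$, and also $U^{-1}$, therefore satisfies
\begin{equation}\label{eq:step}
\E U=\big(1+\tfrac{d+1}4\eps+O(\eps^2)\big)I,\quad
\operatorname{Var}\tr(HU)=\eps\tr H^2+o(\eps),\quad\|U-I\|_p=O(\eps^{1/2}).
\end{equation}

\begin{lemma}\label{lem:static}
For either parity, the law of $\widetilde L$ under $\pi_\sigma$ converges weakly
in $C([0,\ell];\cP)$ to a probability measure $\mathsf P_{u,v}$, which satisfies
\eqref{eq:main} and \eqref{eq:logdet}. Under $\pi_\sigma$, the variable
$\Xi:=\exp\max_{i,j}\dist(\widetilde L_i,\widetilde L_j)$ is bounded in $L^p$,
and for each $i$,
\begin{equation}\label{eq:space}
\Big\|\max_{j:\,\eps|j-i|\le\delta}\dist(\widetilde L_i,\widetilde L_j)\wedge1\Big\|_p\le C\delta^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:step} and diffusion approximation \cite[Section~7.4]{EK}, the
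unweighted walks $\widetilde L$ and $\widetilde R$ converge to \eqref{eq:bm}.
The walk $\widetilde Y$, which takes two steps per edge, converges to $Y$. These
walks and their inverses have coefficients of linear growth. The Burkholder and
Gronwall inequalities therefore bound their suprema in $L^p$ and give
\eqref{eq:space} under $\PP_\sigma$.

The ratio $|R_N|/|L_N|$ and the matrix $Y_{2N}$ are unchanged by the rescaling,
while
\[
Q^\sigma_{L,R}=\kappa^{-1}Q^\sigma_{\widetilde L,\widetilde R},\qquad
\Sigma_N=\kappa^{-1}\sum_i\widetilde Y_{2i-1}.
\]
These are Riemann sums for $Q_{L,R}$ and $\int_0^\ell Y_x\,\dd x$. By
Lemma~\ref{lem:zeta}, the integrands in \eqref{eq:KN} and \eqref{eq:pi} are
continuous functionals bounded by powers of the suprema above. So they are
bounded in $L^p$. It follows that $K_N\to\mathfrak K_\ell(u,v)\in(0,\infty)$ and
that the laws converge to \eqref{eq:main}. The moment bounds pass from
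$\PP_\sigma$ to $\pi_\sigma$ by the Cauchy--Schwarz inequality.

By Theorem~\ref{thm:polymer}(ii), the process $\log|\widetilde L_i|$ has the
$\PP^*$-law of
\[
-\frac12\log|\widetilde Y_{2i}|+\frac12\sum_{j\le i}(-1)^{j-\sigma}
\big(\log|\widetilde V_{2j-1}|-\log|\widetilde V_{2j}|\big).
\]
Under the unweighted law the summands are independent, their means cancel in
pairs, and each has variance $2d\eps+o(\eps)$. The covariance of the $j$-th
summand with $\widetilde V_{2j-1}+\widetilde V_{2j}$ is $o(\eps)$. So the second
term converges, jointly with $\widetilde Y$, to $\sqrt{d/2}\,\mathbb B$ with
$\mathbb B$ independent of $Y$. Reweighting gives \eqref{eq:logdet}.
\end{proof}

\subsection{Convergence of the dynamics}
Start the polymer from $\pi_0$. Put $\tZ_n(i)=\kappa^nZ_n(i)$ at late sites and
$\tZ_n(i)=\kappa^{n-1}Z_n(i)$ at early sites. Place this value at
$(t,x)=(\eps^2n,\eps i)$ and interpolate bilinearly. At every time $n$, the
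class of $\tZ_n$ has the law in Lemma~\ref{lem:static}. Let $\Xi_n$ be the
corresponding variable $\Xi$.

The update now reads $\tZ_{n+1}(i)=S^{1/2}US^{1/2}$, where $S$ is the
\emph{average} of the neighboring values and $\|U-I\|_p=O(\eps^{1/2})$. In the
bulk $U=2\kappa W$, and
\begin{equation}\label{eq:bulk}
\E U=I,\qquad\operatorname{Var}\tr(HU)=\tfrac\eps2\tr H^2+o(\eps).
\end{equation}
At $i=0$ we have $U=\kappa W$, and
\begin{equation}\label{eq:bdry}
\E U=\big(1-\eps(u-\tfrac{d+1}4)+O(\eps^2)\big)I.
\end{equation}
The same holds at $i=N$ with $v$ in place of $u$. For a function $\phi$ set
\[
A_n(\phi):=2\eps\sum_{i\equiv n}\phi(\eps i)\,\tZ_n(i),
\]
where the terms $i=0$ and $i=N$ carry an extra factor $1/2$.

\begin{lemma}\label{lem:tight}
The laws of $\tZ$ are tight in $C([0,\infty)\times[0,\ell];\cP)$.
\end{lemma}
\begin{proof}
Fix a site $i$ and times $n<n'$ with $h:=\eps^2(n'-n)$ small. Put
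$\delta=h^{1/4}$, so that $\delta\ge\eps^{1/2}$. Choose a smooth probability
density $\phi$ with $|\phi^{(k)}|\le C\delta^{-1-k}$, supported on an interval
of length $\delta$ that is within $2\delta$ of $\eps i$ and at distance at least
$\delta$ from the boundary. Write $A_m=A_m(\phi)$. The weights in $A_m$ sum to
$1+O(\eps/\delta)$, so \eqref{eq:space} gives, for every $m$,
\[
\|\dist(A_m,\tZ_m(i))\wedge1\|_p\le C(\delta^{1/2}+\eps/\delta)\le Ch^{1/8}.
\]
Condition on the past at time $n$, and apply a congruence so that $A_n=I$. Let
$\tau$ be the first $m>n$ with $\|A_m-I\|>1/2$. For $n\le m<\tau$ and all $j$,
\[
\tZ_m(j)\le2\,\Xi_mA_m\le3\,\Xi_mI.
\]
By \eqref{eq:bulk} and summation by parts, the conditional mean of
$A_{m+1}-A_m$ is then at most $C\eps^2\delta^{-2}\Xi_m$. Its centered part is a
sum of conditionally independent terms, with conditional $L^p$ norm at most
$C\eps\delta^{-1/2}\Xi_m$. Burkholder's inequality and the moment bound on
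$\Xi_m$ give
\[
\|\dist(A_n,A_{n'})\wedge1\|_p\le C\|A_{n'\wedge\tau}-I\|_p
\le C\big(h\delta^{-2}+h^{1/2}\delta^{-1/2}\big)\le Ch^{3/8}.
\]
Altogether, at lattice points,
\[
\|\dist(\tZ(t,x),\tZ(t',x'))\wedge1\|_p\le C\big(|t-t'|^{1/8}+|x-x'|^{1/2}\big).
\]
Kolmogorov's chaining argument with $p>10$ gives equicontinuity in probability
for $\dist$. Since $\tZ(0,0)=I$ and balls are compact, tightness follows.
\end{proof}

\begin{proposition}\label{prop:conv}
The solution of \eqref{eq:spde} with initial law $\mathsf P_{u,v}$ has infinite
lifetime, and $\tZ$ converges to it in law.
\end{proposition}
\begin{proof}
Let $Z$ be a subsequential limit, and let $\phi\in C^3[0,\ell]$ satisfy the
boundary conditions in \eqref{eq:spde}. By \eqref{eq:bulk}, \eqref{eq:bdry} and
Taylor's formula, the conditional mean of $A_{n+1}(\phi)-A_n(\phi)$ is
\[
\eps^2A_n(\phi''/2)+O(\eps^3)\max_i\|\tZ_n(i)\|
\]
plus one term from each boundary. The left one is $\eps^2\phi'(0)\tZ_n(0)$ for
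even $n$. For odd $n$ it is
\[
-\eps^2\big(u-\tfrac{d+1}4\big)\phi(0)\tZ_n(1)=-\eps^2\phi'(0)\tZ_n(1).
\]
By equicontinuity, consecutive terms cancel up to $o(\eps^2)$. The right
boundary is symmetric.

For symmetric $H$, the conditional variance of $\tr(HA_{n+1}(\phi))$ is
\[
\eps^2\cdot2\eps\sum_{i\equiv n+1}\phi(\eps i)^2\tr(HS_iHS_i)+o(\eps^2)\max_i\|\tZ_n(i)\|^2,
\]
where $S_i$ is the average of the neighbors of $i$. The fourth central moment is
$O(\eps^4)\max_i\|\tZ_n(i)\|^4$. If we stop when $\max_i\|\tZ_n(i)\|$ exceeds a
fixed level, the martingale parts are bounded in $L^4$. So the martingale
property and the brackets pass to the limit. Hence
\[
\mathcal M_t(\phi):=\int_0^\ell\phi\,(Z(t)-Z(0))\,\dd x-\frac12\int_0^t\!\!\int_0^\ell\phi''Z\,\dd x\,\dd r
\]
is a continuous local martingale, and $\tr(H\mathcal M(\phi))$ has bracket
$\int_0^t\!\int_0^\ell\phi^2\tr(HZHZ)\,\dd x\,\dd r$.

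Such functions $\phi$ are dense in $L^2$, so $\mathcal M$ extends to an
orthogonal martingale measure. Since $Z$ is positive definite, L\'evy's theorem
shows that $\xi:=Z^{-1/2}\mathcal M(\dd t\,\dd x)Z^{-1/2}$ is a white noise
independent of $Z(0)$. Taking for $\phi$ the Robin eigenfunctions gives the mild
form of \eqref{eq:spde}. By pathwise uniqueness $Z$ is the maximal solution. Its
lifetime is therefore infinite, and its law does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The law of $\tZ_n$ is $O(d)$-invariant and its class is stationary. By
Lemma~\ref{lem:static} and Proposition~\ref{prop:conv}, $\widehat{Z(t,\cdot)}$
has law $\mathsf P_{u,v}$ for every $t$. Uniqueness is Lemma~\ref{lem:unique}.
\end{proof}

\section{Asymptotics of the normalizing constant}\label{sec:asym}
We return to fixed $\theta$. Put $F(z):=\Gamma(a+z)\Gamma(a-z)$ for $|z|<a$.
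This function is even and strictly log-convex. By \eqref{eq:bartlett}, two
consecutive steps of $Y$ satisfy
\begin{equation}\label{eq:pair}
\E D_{m,m+2}(j)^c=F(\rho_j+c)/F(\rho_j).
\end{equation}
Recall $w_j$ from \eqref{eq:w}. By \eqref{eq:adm}, $|w_j|<a$.

\begin{proposition}\label{prop:rate}
Under \eqref{eq:adm},
\[
\lim_{N\to\infty}\frac1N\log K_N=\Phi:=\sum_{j=1}^d\log\frac{F(w_j)}{F(\rho_j)}.
\]
\end{proposition}
\begin{proof}
(i) \emph{The case $s<0$.} The numbers $u-\rho_j$ and $v+\rho_j$ have negative
sum, so
\[
\max\{F(\rho_j-u),F(\rho_j+v)\}=F(w_j).
\]
In \eqref{eq:shockub}, group the steps of each time interval into pairs. At most
$d+1$ steps are left over, and each pair contributes at most $e^\Phi$ by
\eqref{eq:pair}. Hence $K_N\le CN^Ce^{N\Phi}$. Conversely, the lower bound in
\eqref{eq:sandwich} and independence in $j$ give
\[
K_N\ge\prod_{j=1}^d\ \max_{m\in\{1,2N-1\}}\E\big[D_{0,m}(j)^{-u}D_{m,2N}(j)^v\big]\ge c\,e^{N\Phi}.
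\]

\smallskip\noindent(ii) \emph{The case $s\ge0$.} Let $z_j$ be the point of
$[\rho_j-u,\rho_j+v]$ closest to $0$, so that $|z_j|=|w_j|$. Put
$c_j=z_j-\rho_j\in[-u,v]$. Then \eqref{eq:fanub} and \eqref{eq:pair} give
$K_N\le Ce^{N\Phi}$.

For the lower bound, tilt each step by $\prod_j(g_m)_{jj}^{2c_j}$, and let
$\E'$ denote the tilted expectation. The steps remain independent, and $\|g_m\|$
has finite moments of small positive order. Let
\[
\nu_j:=\E'\log D_{0,2}(j)=(\log F)'(z_j),
\]
which has the sign of $z_j$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\log K_N\ge N\Phi+N\sum_j(v-c_j)\nu_j-s\,\E'\log|\Sigma_N| .
\end{equation}
If $\nu_j>0$ then $c_j=-u$, and if $\nu_j<0$ then $c_j=v$. So
$(v-c_j)\nu_j=s\nu_j^+$ in all cases, and it remains to prove that
\begin{equation}\label{eq:goal}
\limsup_{N\to\infty}\frac1N\,\E'\log|\Sigma_N|\le\sum_j\nu_j^+ .
\end{equation}

The matrices $\wedge^kg_m$ are triangular in lexicographic order. Their diagonal
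entries are $\prod_{j\in\mathcal I}(g_m)_{jj}$ with $\#\mathcal I=k$. So each
entry of $\wedge^kG_{m,m'}$ is a sum of at most $CN^C$ products, each with at
most $\binom dk$ off-diagonal factors. For small $\eta\in(0,1/2)$, subadditivity
of $x\mapsto x^{2\eta}$ and independence give
\[
\E'\|\wedge^kG_{m,m'}\|^{2\eta}\le CN^CB_\eta^{(m'-m)/2},\qquad
B_\eta:=\max_{\mathcal I\subset\{1,\dots,d\}}\E'\prod_{j\in\mathcal I}D_{0,2}(j)^\eta\ge1 .
\]
By the upper bound in \eqref{eq:sandwich}, $\E'|\Sigma_N|^\eta\le CN^CB_\eta^N$.
By Jensen's inequality, the left-hand side of \eqref{eq:goal} is at most
$\eta^{-1}\log B_\eta$. This tends to $\sum_j\nu_j^+$ as $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lyap}(ii)]
By \eqref{eq:convex}, the function $N^{-1}\log(\Gamma_d(\theta)^{2N}K_N)$ is
convex in $\theta$. Since $\Gamma_d(\theta)^2$ is a constant multiple of
$\prod_jF(\rho_j)$, it converges to $\sum_j\log F(w_j)$ plus a constant. The
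limit is differentiable and $w_j$ does not depend on $\theta$. So the
derivatives converge, and
\[
\gamma_N^{(d)}\longrightarrow-\sum_{j=1}^d\big(\psi(a+w_j)+\psi(a-w_j)\big).
\]
Apply this in dimension $k$ with the lowered parameters. The number $a$ is
unchanged, and the $w_j$ become
\[
\min\big\{0,\ u-\rho_1+\tfrac{j-1}2,\ v-\rho_1+\tfrac{k-j}2\big\},\qquad j=1,\dots,k .
\]
For two nondecreasing sequences $(x_j)$ and $(y_j)$, the numbers
$\min\{x_j,y_{k+1-j}\}$, $j\le k$, are the $k$ smallest terms of their union.
So the list above is a permutation of $b_1,\dots,b_k$, and the claim follows by
subtraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
Sample the continuous process $Y$ at the points $m/2$. This gives a walk whose
steps, together with their inverses, have all moments. Passing to the limit in
\eqref{eq:bartlett} as in Lemma~\ref{lem:static}, the variables
$\log(g_m)_{jj}^2$ are independent Gaussians with mean $\rho_j$ and variance
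$1$. So \eqref{eq:pair} holds with $F(z)=e^{z^2}$. The proof of
Proposition~\ref{prop:rate} used only Lemma~\ref{lem:tri}, the independence of
the diagonal entries, \eqref{eq:pair} with $F$ even and strictly log-convex, and
the finiteness of moments. It therefore applies to this walk for all real $u,v$,
with
\[
\Phi(u,v)=\sum_j(w_j^2-\rho_j^2).
\]

Let $N=\lfloor\ell\rfloor$, and let $\Xi$ be the supremum of
$e^{\dist(Y_x,Y_{x'})}$ over $x,x'\in[0,\ell]$ with $|x-x'|\le2$. A union bound
gives $\E\Xi^p\le C_p\ell$ for every $p$. The integrands defining
$\mathfrak K_\ell$ and the $K_N$ of the sampled walk agree up to a factor
between $(2\Xi)^{-C}$ and $(2\Xi)^C$. H\"older's inequality in both directions
gives, for every $q>1$,
\[
q\,\Phi\Big(\frac uq,\frac vq\Big)\le\liminf_{\ell\to\infty}\frac{\log\mathfrak K_\ell}\ell
\le\limsup_{\ell\to\infty}\frac{\log\mathfrak K_\ell}\ell\le\frac{\Phi(qu,qv)}q .
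\]
Letting $q\downarrow1$ proves the first claim.

Finally,
$\E|Y^*_\ell|^\lambda=\mathfrak K_\ell(u-\lambda,v+\lambda)/\mathfrak K_\ell(u,v)$.
Off the stated half-lines, $\lambda\mapsto\Phi(u-\lambda,v+\lambda)$ is
differentiable at $0$, with derivative
$-2\sum_j\mathfrak m(u-\rho_j,v+\rho_j)$. By Chernoff's bound,
$\ell^{-1}\log|Y^*_\ell|$ converges in probability to this derivative. The
second claim follows from \eqref{eq:logdet}.
\end{proof}

\appendix
\section{An identity for the two-layer weight}
The following lemma contains the Cauchy and Littlewood identities behind the
two-layer construction of \cite{BO}. We include the short proof. Fix a site $i$
and the values $(L_j,M_j)$ at its $n\in\{1,2\}$ neighbors. Let $\beta=u$ if
$i=0$, $\beta=v$ if $i=N$, and $\beta=0$ otherwise. Put $\alpha=n\theta+\beta$.
Let $\wt^-$ and $\wt^+$ be the products of the factors of \eqref{eq:wt} that
involve $(L_i,M_i)$, when $i$ is early and late respectively.

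\begin{lemma}\label{lem:local}
The functions $\wt^-$ and $\wt^+$ have the same finite integral over
$(L_i,M_i)$. Under the normalized weight $\wt^+$, the matrix $L_i$ has the law
of $S^{1/2}WS^{1/2}$, with $S=\sum_jL_j$ and $W\sim\IW(\alpha)$.
\end{lemma}
\begin{proof}
The dependence of $\wt^+$ on $L_i$ is through
$|L_i|^{-\alpha}e^{-\tr(SL_i^{-1})}$, which gives the second claim. Put
$A=\sum_jL_j^{-1}$, $B=\sum_jM_j$, $p=\prod_j|L_j|$, $q=\prod_j|M_j|$, and
\[
\mathcal K_c:=\int|X|^ce^{-\tr(AX+BX^{-1})}\mu(\dd X).
\]
Let $T\in\cP$ solve $TAT=B$. The substitution $X\mapsto TX^{-1}T$ gives
$\mathcal K_c=(|B|/|A|)^c\,\mathcal K_{-c}$. By \eqref{eq:gamma},
\[
\int\wt^-=\Gamma_d(\alpha)(pq)^{-\theta}\Big|\sum_jM_j^{-1}\Big|^{-\alpha}\mathcal K_{n\theta-\beta},
\qquad
\int\wt^+=\Gamma_d(\alpha)(pq)^{\theta}|S|^{-\alpha}\mathcal K_{\beta-n\theta}.
\]
For $n=2$ we have $\beta=0$, $|\sum_jM_j^{-1}|=|B|/q$ and $|S|=p|A|$. Both sides
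then equal $\Gamma_d(\alpha)(q/p)^\theta|A|^{-2\theta}\mathcal K_{-2\theta}$.
For $n=1$ we have $|A|=1/p$ and $|B|=q$. Both sides then equal
$\Gamma_d(\alpha)q^\theta p^{-\beta}\mathcal K_{\beta-\theta}$.
\end{proof}

\end{document}
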